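\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Win}{\mathbb{W}^{\mathrm{in}}}
\newcommand{\Wout}{\mathbb{W}^{\mathrm{out}}}
\newcommand{\Nin}{N^{\mathrm{in}}}
\newcommand{\Nout}{N^{\mathrm{out}}}

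\title{Renormalized Oscillation Theory for\\ Partial Differential Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove renormalized oscillation theorems in every space dimension. For a class of self-adjoint operators containing Schr\"odinger systems and Dirac and Maxwell operators, the dimension of the spectral subspace of an interval $(\lambda_1,\lambda_2)$ equals the number of times that solutions at $\lambda_1$ and $\lambda_2$ have equal Cauchy data on the boundary of an expanding bounded domain. The count involves no signs, and the interval may be an entire gap of the essential spectrum. Inside the continuous spectrum, the same count yields the multiplicities of embedded eigenvalues and the density of states. As an application, we obtain separate Weyl laws for the real and the non-real transmission eigenvalues of a homogeneous star-shaped medium, for all but countably many refractive indices.
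\end{abstract}

\section{Introduction}\label{introduction}

For a connected open set $\Omega\subset\R^d$ and a self-adjoint operator $H$ in $L^2(\Omega,\C^N)$, we consider the equation
\begin{equation}\label{equation}
Hy=\lambda y.
\end{equation}
We do not assume that $H$ is semibounded or that its spectrum is discrete. Given real numbers $\lambda_1<\lambda_2$, we would like to compute the \emph{spectral count}
\begin{equation*}
\mathcal N((\lambda_1,\lambda_2)):=\dim\ran\one_{(\lambda_1,\lambda_2)}(H)
\end{equation*}
using only solutions of (\ref{equation}) at $\lambda_1$ and $\lambda_2$. This is the number of eigenvalues in $(\lambda_1,\lambda_2)$, with multiplicity, unless that interval contains essential spectrum, in which case it is infinite. For $d=1$, renormalized oscillation theory computes it as the number of zeros of a Wronskian.

In place of the independent variable of an ordinary differential equation we use a continuous function $\rho:\Omega\to[0,\infty)$ with $\inf\rho=0$ and $\sup\rho=\infty$. We require that its level sets have measure zero and that the sets
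\begin{equation*}
\Omega_t:=\{x\in\Omega:\rho(x)<t\},\qquad t>0,
\end{equation*}
be bounded and connected. The basic example is $\Omega=\R^d$, $\rho(x)=|x|$. Functions on $\Omega_t$ are extended by zero, $\chi_t$ denotes multiplication by the indicator of $\Omega_t$, and
\begin{equation*}
\D_t:=\{u\in\dom H:u=\chi_tu\},\qquad \D_t^-:=\bigcup_{s<t}\D_s.
\end{equation*}
The following three conditions will be called Assumptions {\bf (A)}. First, $H$ is local: if $u\in\dom H$ vanishes on an open set, so does $Hu$. Second, $\D_t^-$ is dense in $L^2(\Omega_t,\C^N)$ for each $t$. Third, there is a bounded open interval $J\supset[\lambda_1,\lambda_2]$ such that $\chi_t\one_J(H)$ is compact for each $t$.

\begin{definition}
A function $y\in L^2(\Omega_t,\C^N)$ is a $\lambda$-solution on $\Omega_t$ if $\langle y,(H-\lambda)\varphi\rangle=0$ for all $\varphi\in\D_t^-$. We set
\begin{align*}
\Win_t&:=\{(y_1,y_2): y_j\text{ is a $\lambda_j$-solution on }\Omega_t,\ \ y_2-y_1\in\dom H\},\\
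\Wout_t&:=\{y\in\dom H: Hy=\lambda_1y\text{ on }\Omega_t,\ \ Hy=\lambda_2y\text{ on }\Omega\setminus\Omega_t\},
\end{align*}
and define the counting functions
\begin{equation*}
\Nin(T):=\sum_{0<t<T}\dim\Win_t,\qquad \Nout(T):=\sum_{0<t<T}\dim\Wout_t.
\end{equation*}
\end{definition}

These spaces play the role of the kernel of the Wronskian. For $H=-\Delta+V$ on $\R^d$, with $V$ and $\partial\Omega_t$ smooth, the condition $y_2-y_1\in\dom H$ says that
\begin{equation*}
y_1=y_2\quad\text{and}\quad\partial_\nu y_1=\partial_\nu y_2\quad\text{on }\partial\Omega_t.
\end{equation*}
Thus $\Win_t$ can be identified with $\ker(\Lambda_t(\lambda_1)-\Lambda_t(\lambda_2))$ whenever the Dirichlet-to-Neumann maps $\Lambda_t(\lambda_j)$ of $\Omega_t$ exist. Likewise, an element of $\Wout_t$ is an interior solution at $\lambda_1$ whose Cauchy data match those of a square integrable exterior solution at $\lambda_2$.

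We use two further assumptions.

\medskip
{\bf (B1)} For $j=1,2$ and every $t$, a $\lambda_j$-solution on $\Omega_t$ that vanishes on a non-empty open subset of $\Omega_t$ is zero.

\medskip
{\bf (B2)} In the graph norm of $H$, $\D_t^-$ is dense in $\D_t$ for every $t$, and $\bigcup_t\D_t$ is dense in $\dom H$.

\medskip
Assumption {\bf (B1)} is weak unique continuation, and the last part of {\bf (B2)} is the analogue of the limit-point condition. All of the assumptions are verified in Section \ref{examples} for Schr\"odinger systems and for Dirac and Maxwell operators.

\begin{remark}\label{history}
Renormalized oscillation theory is due to Gesztesy, Simon and Teschl \cite{GST}, for scalar Sturm--Liouville operators. It was extended to Dirac operators in \cite{Teschl} and to Hamiltonian systems in \cite{GZ}. Howard and Sukhtayev \cite{HS1}, whose paper is our starting point, explained it by the monotonicity of a Maslov index and allowed nonlinear dependence on $\lambda$. They treated singular systems in \cite{HS2}. All of these results concern $d=1$.

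For $d\ge2$, the Morse index theorems of Smale \cite{Smale} and Uhlenbeck \cite{Uhlenbeck}, and their Maslov index versions \cite{DJ,CJM,CJLS}, count the eigenvalues of a semibounded operator below a given level. That number is infinite for a level in a gap of the essential spectrum. Subtracting two such counts on a truncated domain does not solve the problem, because the artificial boundary can create eigenvalues in the gap. We know of no earlier oscillation theorem that counts eigenvalues in gaps for $d\ge2$ without separation of variables.
\end{remark}

Our first theorem uses only solutions on bounded domains.

\begin{theorem}\label{in-theorem}
Let Assumptions {\bf (A)}, {\bf (B1)} and {\bf (B2)} hold. Then $\Nin(T)$ is finite for every $T$, and
\begin{equation}\label{in-formula}
\mathcal N((\lambda_1,\lambda_2))=\sum_{t>0}\dim\Win_t.
\end{equation}
Moreover, $\Nin(T)$ is the minimum of $\dim\ran\one_{(\lambda_1,\lambda_2)}(\tilde S)$ over all self-adjoint extensions $\tilde S$ of $H|_{\D_T}$ in $L^2(\Omega_T,\C^N)$.
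\end{theorem}

Either endpoint may be an eigenvalue or a point of the essential spectrum. In particular, an interval is free of spectrum exactly when the Cauchy data never match, and the eigenvalues in a gap are finite in number exactly when the Cauchy data at the two band edges match only finitely often. The last assertion of the theorem says that $\Nin(T)$ counts those eigenvalues of the truncated problem which no boundary condition can remove.

Our second theorem is the direct analogue of the Wronskian formula in \cite[Theorem 1.1]{HS1}. It does not require {\bf (B2)}, so $\Omega_t$ may be rough and may meet a boundary on which $H$ carries boundary conditions.

\begin{theorem}\label{out-theorem}
Let Assumptions {\bf (A)} and {\bf (B1)} hold, and suppose $\lambda_2\notin\sigma_{\rm ess}(H)$. Then $\Nout(T)$ is finite for every $T$, and
\begin{equation}\label{out-formula}
\mathcal N((\lambda_1,\lambda_2))=\sum_{t>0}\dim\Wout_t.
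\end{equation}
If {\bf (B2)} also holds, then $\Nin(T)\le\Nout(T)$ for every $T$.
\end{theorem}

When $(\lambda_1,\lambda_2)$ meets the essential spectrum, both sides of (\ref{in-formula}) are infinite, but $\Nin(T)$ still carries exact information. We prove three results of this kind.
\begin{itemize}
\item For Schr\"odinger systems with asymptotically constant potentials, the count $\Nin(T)$ for the interval $(\lambda-c/T,\lambda+c/T)$ eventually equals $\dim\ker(H-\lambda)$, even if $\lambda$ is embedded in the continuous spectrum (Theorem \ref{embedded-theorem}).
\item For ergodic potentials, $\Nin(T)/|\Omega_T|$ converges to the density of states of $(\lambda_1,\lambda_2)$ (Theorem \ref{ergodic-theorem}). This carries the rotation number formula of Johnson and Moser \cite{JM} to all dimensions.
\item For $H=-\Delta$, the zeros of our Wronskian are the real interior transmission eigenvalues of scattering theory. The existence of non-real ones has been an open question outside spherically stratified media; see \cite{LC,CCH}. We show that they exist, and find their Weyl law, for every smooth strictly star-shaped domain and all but countably many constant refractive indices (Theorem \ref{transmission-theorem}).
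\end{itemize}

\begin{remark}\label{method}
For $H=-\Delta+V$, the operator $\Lambda_t(\lambda_1)-\Lambda_t(\lambda_2)$ is compact from $H^{1/2}$ to $H^{-1/2}$. For $d\ge2$ the two spaces of interior Cauchy data therefore do not form a Fredholm pair, and the usual Maslov index is unavailable. We instead apply a Morse index argument in the manner of \cite{Smale,Uhlenbeck} to the form $\langle(H-\lambda_1)u,(H-\lambda_2)u\rangle$, along two different families of subspaces.

This form is classical. It underlies Krein's theory of extensions with a gap \cite{Krein} and the eigenvalue enclosures discussed in \cite{DP}, and it appears in the fourth-order formulation of the transmission problem \cite{RS}. Our second family corresponds to the compressed resolvents used for $d=1$ in \cite{GZ}. The new step is to identify the null spaces along the two families with $\Win_t$ and $\Wout_t$ in any dimension.
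\end{remark}

Section \ref{index-section} sets up the index of a form along a family of subspaces, and Section \ref{direction-section} shows that all crossings contribute with the same sign. Theorems \ref{in-theorem} and \ref{out-theorem} are proved in Section \ref{proofs}, and Section \ref{applications} contains the applications. An appendix treats nonlinear dependence on $\lambda$.

\section{The Index of a Form Along a Nest}\label{index-section}

Let $q$ be a bounded Hermitian form on a Hilbert space $X$, and write $q[u]=q(u,u)$. For a subspace $Y$, let $\ind(q;Y)$ be the supremum of the dimensions of the subspaces of $Y$ on which $q$ is negative definite. Negative definiteness on a finite-dimensional space survives a small change of its basis vectors. Hence, for any increasing family of subspaces $Y_s$,
\begin{equation}\label{closure}
\ind\Big(q;\overline{\textstyle\bigcup_sY_s}\Big)=\sup_s\ind(q;Y_s).
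\end{equation}

\begin{definition}
An increasing family $\{X_t\}_{t\ge0}$ of closed subspaces of $X$, with $X_0=\{0\}$, is an admissible nest for $q$ if the following hold.

\smallskip\noindent
{\bf (N1)} $X_t=\bigcap_{s>t}X_s$ for $t\ge0$, $X_t=\overline{\bigcup_{s<t}X_s}$ for $t>0$, and $\bigcup_tX_t$ is dense in $X$.

\smallskip\noindent
{\bf (N2)} For each $t$ there are $c>0$ and a compact operator $K$ from $X_t$ to a Hilbert space such that $q[u]\ge c\|u\|_X^2-\|Ku\|^2$ on $X_t$.
\end{definition}

The operator representing $q$ on $X_t$ gives an orthogonal decomposition $X_t=E_t^-\oplus E_t^0\oplus E_t^+$ into its negative, null and positive spectral subspaces. By {\bf (N2)}, the dimensions
\begin{equation*}
m^-(t):=\dim E_t^-=\ind(q;X_t),\qquad m^0(t):=\dim E_t^0
\end{equation*}
are finite. Note that $E_t^0=\{u\in X_t:q(u,\varphi)=0\text{ for all }\varphi\in X_t\}$.

\begin{lemma}\label{semicontinuity}
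For an admissible nest the following hold.

\smallskip\noindent
(i) If $t>0$, then $m^-(s)=m^-(t)$ for all $s<t$ close to $t$.

\smallskip\noindent
(ii) If $t\ge0$, then $m^-(s)+m^0(s)\le m^-(t)+m^0(t)$ for all $s>t$ close to $t$.
\end{lemma}

\begin{proof}
Item (i) follows from (\ref{closure}) and {\bf (N1)}, since $m^-$ is non-decreasing and integer-valued.

Suppose (ii) fails, and put $F=E_t^-\oplus E_t^0$. Then there are $s_j\downarrow t$ and unit vectors $u_j\in X_{s_j}$ with $u_j\perp F$ and $q[u_j]\le0$. Along a subsequence, $u_j$ converges weakly to some $u$. By {\bf (N1)} we have $u\in X_t$, and $u\perp F$, so $u\in E_t^+$. Take $c$ and $K$ from {\bf (N2)} for $X_{s_1}$. Then $Ku_j\to Ku$ and $\|Ku_j\|^2\ge c$, so $u\ne0$. The non-negative form $q[\cdot]+\|K\cdot\|^2$ is weakly lower semicontinuous, so $q[u]\le\liminf q[u_j]\le0$. This is impossible for a non-zero element of $E_t^+$.
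\end{proof}

\section{Direction of Crossings}\label{direction-section}

We call $t$ a \emph{crossing} if $m^0(t)>0$. The following condition, which we will deduce from unique continuation, forces every crossing to raise the index by its full multiplicity.

\medskip
{\bf (N3)} $E_t^0\cap X_s=\{0\}$ whenever $s<t$.

\begin{lemma}\label{monotonicity}
If an admissible nest satisfies {\bf (N3)}, then $m^-(t)\ge m^-(s)+m^0(s)$ for $s<t$.
\end{lemma}

\begin{proof}
Let $u\in E_s^-\oplus E_s^0$, so that $q[u]\le0$. If the projection of $u$ onto $E_t^-$ vanishes, then $u\in E_t^0\oplus E_t^+$, and $q[u]\le0$ forces $u\in E_t^0$. By {\bf (N3)}, $u=0$. The projection is thus injective on $E_s^-\oplus E_s^0$.
\end{proof}

\begin{proposition}\label{index-formula}
If an admissible nest satisfies {\bf (N3)}, then
\begin{equation*}
\ind(q;X_T)=\sum_{0<t<T}m^0(t)<\infty\quad(T>0),\qquad
\ind(q;X)=\sum_{t>0}m^0(t).
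\end{equation*}
\end{proposition}

\begin{proof}
By Lemma \ref{monotonicity}, there are at most $m^-(T)$ crossings in $(0,T)$. Lemmas \ref{semicontinuity} and \ref{monotonicity} show that $m^-(s)=m^-(t)$ for $s$ slightly below $t$, and that $m^-(s)=m^-(t)+m^0(t)$ for $s$ slightly above $t$. Taking $t=0$, we see that $m^-$ vanishes near $0$. Adding the jumps of $m^-$ gives the first formula, and the second follows from (\ref{closure}).
\end{proof}

\section{Proofs of Theorems \ref{in-theorem} and \ref{out-theorem}}\label{proofs}

Write $\delta=\lambda_2-\lambda_1$, $r=\delta/2$ and $\lambda_0=(\lambda_1+\lambda_2)/2$. We give $\dom H$ the graph norm $\|\cdot\|_X$ and set
\begin{equation}\label{form}
\begin{aligned}
q(u,v)&:=\langle(H-\lambda_1)u,(H-\lambda_2)v\rangle=\langle(H-\lambda_2)u,(H-\lambda_1)v\rangle\\
&\phantom{:}=\langle(H-\lambda_0)u,(H-\lambda_0)v\rangle-r^2\langle u,v\rangle.
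\end{aligned}
\end{equation}
This is the form of $p(H)$, where $p(x)=(x-\lambda_1)(x-\lambda_2)$. Let $P=\one_{(\lambda_1,\lambda_2)}(H)$. Then $q$ is negative definite on $\ran P$ and non-negative on $\dom H\cap\ker P$, so
\begin{equation}\label{total-index}
\ind(q;\dom H)=\mathcal N((\lambda_1,\lambda_2)).
\end{equation}
Since $p(x)\ge c(1+x^2)-C\one_J(x)$ for suitable $c,C>0$, we also have
\begin{equation}\label{garding}
q[u]\ge c\|u\|_X^2-C\|\one_J(H)u\|^2,\qquad u\in\dom H.
\end{equation}

We record three consequences of the assumptions.
\begin{itemize}
\item If $u\in\D_t$, then $Hu=\chi_tHu$. This follows from locality on $\{\rho>t\}$, because $\{\rho=t\}$ has measure zero.
\item If $y\in\dom H$ and $Hy=\lambda y$ on $\Omega_t$, then $\chi_ty$ is a $\lambda$-solution on $\Omega_t$. By {\bf (B1)}, an element of $\ker(H-\lambda_2)$ that vanishes on a non-empty open set is therefore zero.
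\item For $0<s<t$, the open set $\{s<\rho<t\}$ is non-empty, because $\Omega$ is connected.
\end{itemize}

\subsection{Proof of Theorem \ref{in-theorem}}

We apply Proposition \ref{index-formula} with $X=\dom H$ and $X_t=\D_t$. These subspaces are closed. The first part of {\bf (N1)} holds because the level sets of $\rho$ have measure zero, and the rest of {\bf (N1)} is {\bf (B2)}. On $\D_t$ we have $\one_J(H)u=\one_J(H)\chi_tu$, so {\bf (N2)} follows from (\ref{garding}) and {\bf (A)}.

\emph{The null spaces.} We claim that
\begin{equation}\label{bijection}
u\longmapsto(y_1,y_2):=\big((H-\lambda_2)u,\ (H-\lambda_1)u\big)
\end{equation}
is a linear bijection from $E_t^0$ onto $\Win_t$.

Let $u\in E_t^0$. Both $y_j$ vanish outside $\Omega_t$, and (\ref{form}) gives $\langle y_j,(H-\lambda_j)\varphi\rangle=q(u,\varphi)=0$ for $\varphi\in\D_t$. Also, $y_2-y_1=\delta u\in\dom H$. Hence (\ref{bijection}) maps $E_t^0$ injectively into $\Win_t$.

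Conversely, let $(y_1,y_2)\in\Win_t$ and put $u=(y_2-y_1)/\delta\in\D_t$. For $\varphi\in\D_t^-$,
\begin{equation*}
\langle(H-\lambda_2)u,\varphi\rangle=\langle u,(H-\lambda_2)\varphi\rangle
=-\delta^{-1}\langle y_1,(H-\lambda_1-\delta)\varphi\rangle=\langle y_1,\varphi\rangle.
\end{equation*}
Since $\D_t^-$ is dense in $L^2(\Omega_t,\C^N)$, we get $(H-\lambda_2)u=y_1$, and then $(H-\lambda_1)u=y_1+\delta u=y_2$. It follows that $q(u,\varphi)=\langle y_1,(H-\lambda_1)\varphi\rangle=0$ for $\varphi\in\D_t^-$, and by {\bf (B2)} for all $\varphi\in\D_t$. Thus $u\in E_t^0$.

\emph{Monotonicity.} If $u\in E_t^0\cap\D_s$ with $0<s<t$, then $y_1$ and $y_2$ vanish on $\{s<\rho<t\}$. By {\bf (B1)} both are zero, so $u=0$. This is {\bf (N3)}. Proposition \ref{index-formula} now yields
\begin{equation}\label{finite-count}
\Nin(T)=\ind(q;\D_T)<\infty,
\end{equation}
and, together with (\ref{total-index}), it yields (\ref{in-formula}).

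\emph{The minimum.} Let $S=H|_{\D_T}$, a closed, densely defined, symmetric operator in $L^2(\Omega_T,\C^N)$. For a self-adjoint extension $\tilde S$, the form $\tilde q$ built from $\tilde S$ as in (\ref{form}) extends $q|_{\D_T}$. Applying (\ref{total-index}) to $\tilde S$ gives $\dim\ran\one_{(\lambda_1,\lambda_2)}(\tilde S)\ge\Nin(T)$.

For equality we use Krein's extension at $\lambda_2$. First, $S-\lambda_2$ is bounded away from zero. Otherwise there are unit vectors $u_j\in\D_T$ with $(H-\lambda_2)u_j\to0$. Then $u_j-\one_J(H)\chi_Tu_j\to0$, so a subsequence converges to a unit vector in $\ker(H-\lambda_2)$ that vanishes on $\{\rho>T\}$. This is impossible.

Let $M$ be the orthogonal complement in $L^2(\Omega_T,\C^N)$ of the closed space $\ran(S-\lambda_2)$. Then $M\cap\D_T=\ker(S-\lambda_2)=\{0\}$, and we define
\begin{equation*}
\tilde S(u+\phi):=Su+\lambda_2\phi,\qquad u\in\D_T,\quad\phi\in M.
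\end{equation*}
The operator $\tilde S-\lambda_2$ is symmetric, and its kernel and range together span the whole space, so it is self-adjoint. Finally,
\begin{equation*}
\tilde q[u+\phi]=\langle(S-\lambda_1)u+\delta\phi,(S-\lambda_2)u\rangle=q[u].
\end{equation*}
Hence $\tilde q$ has index $\Nin(T)$. \qed

\subsection{Proof of Theorem \ref{out-theorem}}

Let $Z=\ker(H-\lambda_2)$, and let $\Pi$ be the orthogonal projection onto $Z$. By (\ref{form}), $q(z,v)=0$ for $z\in Z$ and $v\in\dom H$. Thus $q$ has index $\mathcal N((\lambda_1,\lambda_2))$ on $X:=\dom H\cap Z^\perp$. Since $\lambda_2\notin\sigma_{\rm ess}(H)$, the space $Z$ is finite-dimensional and $H-\lambda_2:X\to Z^\perp$ has a bounded inverse $R$. This time we use the nest
\begin{equation*}
X_t:=RF_t,\qquad F_t:=L^2(\Omega_t,\C^N)\cap Z^\perp.
\end{equation*}

\emph{Admissibility.} It suffices to check {\bf (N1)} for $F_t$ in $Z^\perp$, and its first part is clear. For the other two parts, let $0<t\le\infty$, with $F_\infty=Z^\perp$, and fix $s_0\in(0,t)$. The map $\chi_{s_0}$ is injective on $Z$, so $\Pi:L^2(\Omega_{s_0},\C^N)\to Z$ is onto and has a linear right inverse $G$. For $f\in F_t$ and $s_0<s<t$, the function $\chi_sf-G\Pi\chi_sf$ lies in $F_s$, and it tends to $f$ as $s\uparrow t$. This proves {\bf (N1)}.

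For $u=Rf\in X_t$ we have $\one_J(H)u=R\one_J(H)\chi_tf$. Hence {\bf (N2)} follows from (\ref{garding}) and {\bf (A)}.

\emph{The null spaces.} An element $u\in X_t$ belongs to $E_t^0$ exactly when $(H-\lambda_1)u\perp F_t$. The orthogonal complement of $F_t$ in $L^2(\Omega_t,\C^N)$ is $\chi_tZ$, so this condition means that
\begin{equation}\label{null-out}
\chi_t(H-\lambda_1)u=\delta\chi_tz
\end{equation}
for some $z\in Z$, which is then unique. Put $y=u-z$. Then $(H-\lambda_1)y=(H-\lambda_1)u-\delta z$ vanishes on $\Omega_t$, and $(H-\lambda_2)y=(H-\lambda_2)u$ vanishes outside $\Omega_t$. Thus $y\in\Wout_t$.

Conversely, if $y\in\Wout_t$, then $u=y-\Pi y$ lies in $X_t$ and satisfies (\ref{null-out}) with $z=-\Pi y$. The two linear maps are inverse to each other, so $\dim E_t^0=\dim\Wout_t$.

\emph{Monotonicity.} Let $u\in E_t^0\cap X_s$ with $0<s<t$, and let $y$ be the corresponding element of $\Wout_t$. On $\{s<\rho<t\}$ we have both $Hy=\lambda_1y$ and $Hy=\lambda_2y$, so $y=0$ there. By {\bf (B1)}, $\chi_ty=0$. Then $(H-\lambda_2)u=-\delta\chi_ty=0$, so $u=0$. This is {\bf (N3)}, and Proposition \ref{index-formula} gives $\Nout(T)=\ind(q;X_T)<\infty$ and (\ref{out-formula}).

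Finally, $u\mapsto u-\Pi u$ preserves $q$ and maps $\D_T$ into $X_T$. Under {\bf (B2)}, (\ref{finite-count}) therefore gives $\Nin(T)\le\Nout(T)$. \qed

\section{Applications}\label{applications}

In this section $\Omega=\R^d$ unless stated otherwise, and $\rho$ is continuous, positive away from $0$, and positively homogeneous of degree one. Thus $\Omega_t=tD$, where $D=\{\rho<1\}$ is star-shaped.

\subsection{Schr\"odinger, Dirac and Maxwell Operators}\label{examples}

We use the classical fact that a vector function $y\in H^2_{\rm loc}$ on a connected open set, satisfying $|\Delta y|\le C(|y|+|\nabla y|)$ locally, is zero if it vanishes on a non-empty open subset. The Carleman estimates in \cite[Section 17.2]{Hormander} prove this after summing over components.

\emph{Schr\"odinger systems.} Let $H=(i\nabla+A)^2+V$, where $A$ is a smooth real vector field and $V$ is a Hermitian matrix function that is locally bounded and bounded below. This operator is essentially self-adjoint on $C_c^\infty$ \cite{BMS}. By elliptic regularity, $\dom H\subset H^2_{\rm loc}$, and the graph norm is equivalent to the $H^2$ norm on functions supported in a fixed compact set. Rellich's compactness theorem gives {\bf (A)}, and the fact just quoted gives {\bf (B1)}.

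If $u\in\D_t$, then $u(\cdot/\theta)\in\D_{\theta t}$ tends to $u$ in $H^2$ as $\theta\uparrow1$. Thus {\bf (B2)} holds, and mollifying shows that
\begin{equation}\label{clamped}
\D_t=H_0^2(tD).
\end{equation}

On a general domain $\Omega$, and for any $\rho$ as in the Introduction, the same arguments give {\bf (A)} and {\bf (B1)} for every self-adjoint realization such that $\chi_t(H-i)^{-1}$ is compact for all $t$. Theorem \ref{out-theorem} therefore covers, for example, Dirichlet waveguides and bounded Lipschitz domains with Neumann conditions.

\emph{Dirac operators.} Let $H=-i\sum_j\alpha_j\partial_j+V$, where the Hermitian matrices $\alpha_j$ satisfy $\alpha_j\alpha_l+\alpha_l\alpha_j=2\delta_{jl}$, and $V$ is Hermitian and $C^1$. The maximal domain lies in $H^1_{\rm loc}$. Cutting off and mollifying shows that $C_c^\infty$ is dense in it, so $H$ is self-adjoint on that domain. Assumptions {\bf (A)} and {\bf (B2)} follow as above, with $H^1$ in place of $H^2$. Applying $\sum_j\alpha_j\partial_j$ to (\ref{equation}) gives $|\Delta y|\le C(|y|+|\nabla y|)$ locally, and hence {\bf (B1)}.

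\emph{Maxwell operators.} Let $\varepsilon,\mu$ be smooth functions on $\R^3$, bounded above and below by positive constants. The operator
\begin{equation*}
H(E,F)=(i\varepsilon^{-1}\curl F,\,-i\mu^{-1}\curl E),\qquad E,F\in H(\curl),
\end{equation*}
is self-adjoint in $L^2$ with weight $(\varepsilon,\mu)$, and multiplication by $(\sqrt\varepsilon,\sqrt\mu)$ puts it in our setting. Suppose $0\notin[\lambda_1,\lambda_2]$, and choose $J$ with $0\notin\overline J$.

Elements of $\ran\one_J(H)$ satisfy $\operatorname{div}\varepsilon E=\operatorname{div}\mu F=0$. Hence $\one_J(H)$ is bounded from $L^2$ to $H^1_{\rm loc}$, which gives {\bf (A)}. Solutions at $\lambda_j$ satisfy the same divergence equations, and so satisfy a second-order system with principal part $\Delta$. This gives {\bf (B1)}. Dilations and cutoffs in $H(\curl)$ give {\bf (B2)}.

\subsection{Embedded Eigenvalues}

Let $H=-\Delta+V_\infty+W$, where $V_\infty$ is a constant Hermitian matrix and $W$ is a Hermitian $C^1$ matrix function with
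\begin{equation*}
|W(x)|+|x\cdot\nabla W(x)|\to0\quad\text{as }|x|\to\infty.
\end{equation*}
The essential spectrum is $[\min\sigma(V_\infty),\infty)$, and for $N\ge2$ it can contain eigenvalues. We take $\rho(x)=|x|$. The proof below uses a virial argument of the type introduced by Mourre \cite{Mourre}.

\begin{theorem}\label{embedded-theorem}
Let $\lambda\in\R\setminus\sigma(V_\infty)$ and $0<c<\dist(\lambda,\sigma(V_\infty))^{1/2}$. For all sufficiently large $T$, the count $\Nin(T)$ formed with $\lambda_1=\lambda-c/T$ and $\lambda_2=\lambda+c/T$ equals $\dim\ker(H-\lambda)$.
\end{theorem}

\begin{proof}
By (\ref{form}), (\ref{finite-count}) and (\ref{clamped}), the count is the largest dimension of a subspace of $H_0^2(\Omega_T)$ whose non-zero elements satisfy
\begin{equation}\label{quasimode}
\|(H-\lambda)u\|<\frac cT\|u\|.
\end{equation}

We first show that there is no sequence of unit vectors $u_j\in H_0^2(\Omega_{T_j})$, with $T_j\to\infty$, that satisfies (\ref{quasimode}) for $T=T_j$ and tends weakly to zero. Such a sequence would be bounded in $H^2$, so $Wu_j\to0$ and $(x\cdot\nabla W)u_j\to0$ in $L^2$. Integration by parts gives
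\begin{equation*}
2\|\nabla u_j\|^2-\langle(x\cdot\nabla W)u_j,u_j\rangle
=2\re\big\langle(H-\lambda)u_j,\ x\cdot\nabla u_j+\tfrac d2u_j\big\rangle.
\end{equation*}
The right-hand side is at most $2c\|\nabla u_j\|+cd/T_j$, so $\limsup\|\nabla u_j\|\le c$.

On the other hand, $(-\Delta+V_\infty-\lambda)u_j\to0$. Put $\theta=\dist(\lambda,\sigma(V_\infty))$. For $0<\eta<\theta$, the matrix $|\xi|^2+V_\infty-\lambda$ has an inverse of norm at most $1/\eta$ on $\{|\xi|^2\le\theta-\eta\}$. The Fourier transform of $u_j$ therefore tends to zero in $L^2$ on that set. Hence $\liminf\|\nabla u_j\|^2\ge\theta>c^2$, a contradiction.

Now let $Z=\ker(H-\lambda)$ and $\phi_T=\phi(\cdot/T)$, where $\phi\in C_c^\infty(\Omega_1)$ equals $1$ on $\Omega_{1/2}$. For $\psi\in Z$ we have $\phi_T\psi\to\psi$ and
\begin{equation*}
\|(H-\lambda)\phi_T\psi\|\le CT^{-1}\|\psi\|_{H^1(|x|>T/2)}=o(1/T).
\end{equation*}
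If $Z$ were infinite-dimensional, cutting off an orthonormal sequence in $Z$ would produce a sequence of the excluded type. So $\dim Z<\infty$, and (\ref{quasimode}) holds on $\phi_TZ\setminus\{0\}$ for large $T$. The count is thus eventually at least $\dim Z$.

If the count exceeded $\dim Z$ along some sequence $T_j\to\infty$, we could choose unit vectors $u_j\in H_0^2(\Omega_{T_j})$ orthogonal to $Z$ and satisfying (\ref{quasimode}). Every weak limit point of $u_j$ lies in $Z\cap Z^\perp=\{0\}$, which is again excluded.
\end{proof}

\subsection{Ergodic Potentials and the Rotation Number}

Let $H=-\Delta+V_\omega$, where $V_\omega$ is a real, uniformly bounded, measurable random potential that is stationary and ergodic under $\mathbb Z^d$. Periodic and almost periodic potentials are included. With $Q_L=(0,L)^d$, the density of states measure is
\begin{equation*}
k(I):=\E\tr\big(\one_{Q_1}\one_I(H)\one_{Q_1}\big).
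\end{equation*}
It is finite on bounded sets. We use the standard result that the expected Dirichlet eigenvalue counting measures of $Q_L$, divided by $L^d$, converge vaguely to $k$ \cite{PF}.

\begin{theorem}\label{ergodic-theorem}
For all $\lambda_1<\lambda_2$,
\begin{equation*}
\lim_{T\to\infty}\E\,\Big|\frac{\Nin(T)}{|\Omega_T|}-k((\lambda_1,\lambda_2))\Big|=0.
\end{equation*}
\end{theorem}

No continuity of $k$ at $\lambda_1$ or $\lambda_2$ is needed.

\begin{proof}
Write $k_0=k((\lambda_1,\lambda_2))$. For a bounded open set $U$, put $\iota(U)=\ind(q;H_0^2(U))$. By (\ref{finite-count}) and (\ref{clamped}), $\Nin(T)=\iota(TD)$. Functions supported in disjoint sets are $q$-orthogonal, so
\begin{equation}\label{superadditive}
\iota(U)\ge\sum_i\iota(U_i)\quad\text{for disjoint open sets }U_i\subset U.
\end{equation}
For $0<\epsilon<r$, let $I_\epsilon=[\lambda_1+\epsilon,\lambda_2-\epsilon]$, and define $\iota_\epsilon$ like $\iota$ using the endpoints of $I_\epsilon$. The last expression in (\ref{form}) shows that $\iota_\epsilon(U)\uparrow\iota(U)$ as $\epsilon\downarrow0$. Below, $\ell$ and $L$ are positive integers.

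\emph{Upper bound for cubes.} Since $H_0^2(Q_L)$ lies in the domain of the Dirichlet realization, $\iota_\epsilon(Q_L)$ is at most the number of Dirichlet eigenvalues in $I_\epsilon$. Tile $Q_L$ by translates of $Q_\ell$, apply (\ref{superadditive}) to $\iota_\epsilon$, and let $L\to\infty$ through multiples of $\ell$. This gives $\E\,\iota_\epsilon(Q_\ell)\le k(I_\epsilon)\ell^d$. Letting $\epsilon\downarrow0$, we obtain
\begin{equation}\label{cube-upper}
\E\,\iota(Q_\ell)\le k_0\ell^d.
\end{equation}

\emph{Lower bound for cubes.} Let $P=\one_{I_\epsilon}(H)$. Let $Q'\subset Q_L$ be the concentric cube at distance $\lceil\sqrt L\rceil$ from $\partial Q_L$, and set $A=P\one_{Q'}P$. Then $0\le A\le1$ and $\E\tr A=k(I_\epsilon)|Q'|$. The numbers
\begin{equation*}
a_j=\E\|\one_{Q_1}P\one_{Q_1+j}\|_{\rm HS}^2,\qquad j\in\mathbb Z^d,
\end{equation*}
have the finite sum $k(I_\epsilon)$. By stationarity and dominated convergence,
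\begin{equation*}
\E\tr(A-A^2)=\E\|\one_{Q'}P(1-\one_{Q'})\|_{\rm HS}^2=\sum_ja_j\,|Q'\setminus(Q'-j)|=o(L^d).
\end{equation*}
For $0<\eta<1$, let $F\subset\ran P$ be the spectral subspace of $A$ for $(1-\eta,1]$. On $[0,1]$ we have $\one_{(1-\eta,1]}(a)\ge a-\eta^{-1}a(1-a)$. Therefore
\begin{equation*}
\E\dim F\ge k(I_\epsilon)L^d-o(L^d).
\end{equation*}
Choose $\phi\in C_c^\infty(Q_L)$ with $0\le\phi\le1$, equal to $1$ on $Q'$, and with first and second derivatives of size $O(L^{-1/2})$. For $u\in F$,
\begin{equation*}
\|(H-\lambda_0)\phi u\|\le(r-\epsilon+CL^{-1/2})\|u\|,\qquad \|\phi u\|^2\ge(1-\eta)\|u\|^2,
\end{equation*}
with $C$ independent of $\omega$ and $L$. For small $\eta$ and large $L$, the form $q$ is thus negative definite on $\phi F$, so $\iota(Q_L)\ge\dim F$. Since $\epsilon$ is arbitrary, this and (\ref{cube-upper}) give
\begin{equation}\label{cube-limit}
\lim_{L\to\infty}L^{-d}\,\E\,\iota(Q_L)=k_0.
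\end{equation}

\emph{General domains.} Let $U$ be bounded and open, with $|\partial U|=0$. Averaging (\ref{superadditive}) over the $\ell^d$ lattice tilings by translates of $Q_\ell$ gives
\begin{equation*}
\iota(TU)\ge\ell^{-d}\sum_{j\in\mathbb Z^d:\ Q_\ell+j\subset TU}\iota(Q_\ell+j).
\end{equation*}
By the mean ergodic theorem, the right-hand side divided by $|TU|$ tends to $\ell^{-d}\E\,\iota(Q_\ell)$ in $L^1$. In view of (\ref{cube-limit}), the negative part of $\iota(TU)/|TU|-k_0$ tends to zero in $L^1$.

Apply this to $U=D$ and to $U=Q\setminus\overline D$, where $Q\supset\overline D$ is an open cube with sides parallel to the axes. By (\ref{superadditive}) and (\ref{cube-upper}),
\begin{equation*}
\E\,\iota(TD)\le\E\,\iota(TQ)-\E\,\iota\big(T(Q\setminus\overline D)\big)\le k_0|TD|+o(T^d).
\end{equation*}
So the positive part of $\iota(TD)/|TD|-k_0$ also tends to zero in $L^1$.
\end{proof}

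\subsection{Interior Transmission Eigenvalues}

Let $d\ge2$, and suppose in addition that $\rho$ is smooth away from $0$. Then $\partial D$ is smooth and $x\cdot\nu>0$ on $\partial D$, where $\nu$ is the outer normal. Fix a constant refractive index $n>0$, $n\ne1$. A number $\lambda\in\C\setminus\{0\}$ is a \emph{transmission eigenvalue} if there is a non-zero pair $w,v\in L^2(D)$ with
\begin{equation}\label{transmission}
(\Delta+n\lambda)w=0,\qquad(\Delta+\lambda)v=0,\qquad w-v\in H_0^2(D).
\end{equation}
These are the non-zero eigenvalues of the operator $\mathcal P(w,v)=(-n^{-1}\Delta w,-\Delta v)$ in $L^2(D)\oplus L^2(D)$, defined on the pairs with $\Delta w,\Delta v\in L^2(D)$ and $w-v\in H_0^2(D)$.

We use the following published result \cite{Robbiano,PV}; see also \cite{PS}. For a smooth bounded domain, the transmission eigenvalues have finite algebraic multiplicity, and the number of them with $|\lambda|<T^2$, counted with that multiplicity, is
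\begin{equation}\label{total-weyl}
c_d|D|\,(n^{d/2}+1)\,T^d+o(T^d),\qquad c_d:=(2\pi)^{-d}|\{\xi\in\R^d:|\xi|<1\}|.
\end{equation}
This does not say how many of them are real. Lakshtanov and Vainberg \cite{LV} bounded the number of real ones from below, with the coefficient $|n^{d/2}-1|$. The next theorem shows that their bound is asymptotically exact for star-shaped domains.

\begin{theorem}\label{transmission-theorem}
The number of real transmission eigenvalues with $|\lambda|<T^2$, counted with geometric multiplicity, is
\begin{equation}\label{real-weyl}
c_d|D|\,|n^{d/2}-1|\,T^d+o(T^d).
\end{equation}
Suppose that $n$ is not a quotient of two Dirichlet eigenvalues of $-\Delta$ on $D$. Then every real transmission eigenvalue is semisimple, and the number of non-real ones with $|\lambda|<T^2$, counted with algebraic multiplicity, is
\begin{equation}\label{nonreal-weyl}
2c_d|D|\min\{1,n^{d/2}\}\,T^d+o(T^d).
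\end{equation}
\end{theorem}

\begin{proof}
For a solution of (\ref{transmission}), the function $u=w-v\in H_0^2(D)$ satisfies
\begin{equation}\label{u-equations}
(\Delta+\lambda)u=\lambda(1-n)w,\qquad(\Delta+n\lambda)u=\lambda(1-n)v.
\end{equation}
Hence $u\ne0$ and $(\Delta+\lambda)(\Delta+n\lambda)u=0$. Regularity for this elliptic Dirichlet problem shows that $u$, and therefore $w$ and $v$, are smooth on $\overline D$. Pairing the equation with $u$ gives
\begin{equation*}
\|\Delta u\|^2-(1+n)\lambda\|\nabla u\|^2+n\lambda^2\|u\|^2=0,
\end{equation*}
so there are no negative transmission eigenvalues.

For $\lambda=t^2>0$, the dilation $x\mapsto tx$ identifies the solutions of (\ref{transmission}) with $\Win_t$ for $H=-\Delta$ and $\{\lambda_1,\lambda_2\}=\{1,n\}$. The number of real transmission eigenvalues below $T^2$ is therefore exactly $\Nin(T)$. For $V=0$ the density of states of $(\lambda_1,\lambda_2)$ is $c_d|n^{d/2}-1|$, so Theorem \ref{ergodic-theorem} gives (\ref{real-weyl}).

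Next, $\mathcal P$ is symmetric for the indefinite product
\begin{equation*}
[(w,v),(w',v')]:=n\langle w,w'\rangle-\langle v,v'\rangle.
\end{equation*}
Indeed, with $u=w-v$ and $u'=w'-v'$,
\begin{equation*}
\langle\Delta w,w'\rangle-\langle\Delta v,v'\rangle=\langle\Delta v,u'\rangle+\langle\Delta u,v'\rangle+\langle\Delta u,u'\rangle,
\end{equation*}
and in each term $\Delta$ can be moved to the other side because $u,u'\in H_0^2(D)$. If a real transmission eigenvalue $\lambda$ is not semisimple, there is an eigenvector $\Phi=(w,v)$ of the form $(\mathcal P-\lambda)\Psi$. Then
\begin{equation}\label{neutral}
n\|w\|^2-\|v\|^2=[\Phi,\Phi]=[\Psi,(\mathcal P-\lambda)\Phi]=0.
\end{equation}

For real $\kappa$ and a smooth solution of $(\Delta+\kappa)y=0$ on $\overline D$, Rellich's identity reads
\begin{equation*}
2\kappa\|y\|^2=\int_{\partial D}(x\cdot\nu)\big(\kappa|y|^2-|\nabla y|^2\big)
+\re\Big(\big(2x\cdot\nabla y+(d-2)y\big)\partial_\nu\bar y\Big)\,dS.
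\end{equation*}
The functions $w$ and $v$ have the same values and gradients on $\partial D$. Subtracting their Rellich identities therefore leaves
\begin{equation*}
2\big(n\|w\|^2-\|v\|^2\big)=(n-1)\int_{\partial D}(x\cdot\nu)|v|^2\,dS.
\end{equation*}
By (\ref{neutral}), $w=v=0$ on $\partial D$, and both $w$ and $v$ are non-zero. So $n\lambda$ and $\lambda$ are Dirichlet eigenvalues of $-\Delta$ on $D$, which is excluded by the hypothesis on $n$.

All real transmission eigenvalues are thus semisimple, and (\ref{real-weyl}) counts them with algebraic multiplicity as well. Subtracting (\ref{real-weyl}) from (\ref{total-weyl}) gives (\ref{nonreal-weyl}).
\end{proof}

The argument uses both the shape of $D$ and the constancy of $n$. It does not decide the existence of non-real transmission eigenvalues for arbitrary domains and media.

\appendix
\section{Nonlinear Dependence on the Spectral Parameter}

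Here we reduce monotone operator pencils, such as the differential-algebraic example of \cite{HS1}, to the setting above. Let $L$ be self-adjoint in $L^2(\Omega,\C^N)$, and put
\begin{equation*}
\mathcal L(\lambda)=L-B(\lambda),\qquad\lambda\in[\lambda_1,\lambda_2].
\end{equation*}
We assume that $B(\lambda)$ is multiplication by a bounded Hermitian matrix function, that $B$ is continuously differentiable in norm, and that $B'(\lambda)\ge c>0$. We also assume that every $\mathcal L(\lambda)$ is Fredholm, and that $\mathcal L(\lambda_1)$ and $\mathcal L(\lambda_2)$ are invertible. For $a<b$, set
\begin{equation*}
G_{ab}=B(b)-B(a),\qquad H_{ab}=G_{ab}^{-1/2}\mathcal L(a)G_{ab}^{-1/2},
\end{equation*}
and write $G$ and $H$ for the case $(a,b)=(\lambda_1,\lambda_2)$.

\begin{claim}
We have $\sum_{\lambda_1<\lambda<\lambda_2}\dim\ker\mathcal L(\lambda)=\dim\ran\one_{(0,1)}(H)$.
\end{claim}

\begin{proof}
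We use two properties of the spectral flow of paths of self-adjoint Fredholm operators \cite{BLP,Waterstraat}. It is invariant under homotopies with fixed endpoints. Along a $C^1$ path with negative definite derivative and invertible endpoints, there are finitely many crossings, and the flow is minus the sum of the dimensions of the kernels.

If $\mathcal L(a)$ and $\mathcal L(b)$ are invertible, then
\begin{equation*}
\mathcal L(b)^{-1}-\mathcal L(a)^{-1}=G_{ab}^{-1/2}\big(H_{ab}(H_{ab}-1)\big)^{-1}G_{ab}^{-1/2}.
\end{equation*}
The negative index of this difference is therefore $\dim\ran\one_{(0,1)}(H_{ab})$. When $b-a$ is small, the segment from $\mathcal L(a)$ to $\mathcal L(b)$ consists of Fredholm operators, so this index is finite. Summing over a fine partition that avoids the crossings, we see that $\mathcal L(\lambda_2)^{-1}-\mathcal L(\lambda_1)^{-1}$ has finite negative index. Hence $\sigma_{\rm ess}(H)\cap[0,1]=\emptyset$.

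It follows that $H-C$ is Fredholm for every bounded $C$ with $0\le C\le1$, since $\|C-\frac12\|\le\frac12$. Within this convex set, the path $C(\lambda)=G^{-1/2}(B(\lambda)-B(\lambda_1))G^{-1/2}$ is homotopic to the path of scalars from $0$ to $1$. The two spectral flows agree, which is the claim.
\end{proof}

Now let $L$ be one of the Schr\"odinger systems of Section \ref{examples}. Multiplication by $G^{1/2}$ preserves supports and is an isomorphism from $\dom L$ onto $\dom H$. It also takes solutions of $\mathcal L(\lambda_1)y=0$ and $\mathcal L(\lambda_2)y=0$ to $0$-solutions and $1$-solutions for $H$. Our assumptions thus hold for $H$ and the interval $(0,1)$. Consequently, (\ref{in-formula}) and (\ref{out-formula}) count the eigenvalues of the pencil in $(\lambda_1,\lambda_2)$, with $\mathcal L(\lambda_j)$ in place of $H-\lambda_j$ in the definitions of $\Win_t$ and $\Wout_t$.

\end{document}
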